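# Replacing Random Batch Noise by a Gaussian: A Dimension-Free Coupling and Strong Approximation in High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Analyses of Stochastic Gradient Langevin Dynamics (SGLD) and the Random Batch Method (RBM) exploit the approximate Gaussianity of batch noise. We determine how accurate this approximation is. Every sum $S$ of independent centered vectors of norm at most $\beta$ can be coupled with a Gaussian $G$ of the same covariance so that each one-dimensional projection of $S-G$ is subexponential with scale $O(\beta)$. The constant does not depend on the dimension, the number of summands or the covariance. This removes the logarithm from the Wasserstein CLTs of Zhai and of Eldan, Mikulincer and Zhai. It also gives a Komlós–Major–Tusnády approximation with the optimal dimension dependence $\sqrt d$, up to logarithms in the length of the walk. For the multivariate empirical process it gives the rate $n^{-1/2}\log^{d+1}n$, where the earlier bounds for $d\ge3$ lose a power of $n$. Finally, we couple entire trajectories of SGLD and RBM with their Gaussian-noise counterparts at first order in the step size, for every batch size and diffusion strength.

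**Keywords:** CLT, Strong Approximation, Stein Kernels, SGLD, Random Batch Method.

## 1 Introduction

Large-scale sampling and simulation algorithms often replace an expensive average by a small random batch. SGLD (Welling and Teh, 2011) does this for the gradient of a potential, and RBM (Jin et al., 2020) does it for the forces in a particle system. Das, Nagaraj and Raj (2023) analyzed both algorithms by showing that the batch error is nearly Gaussian and can be hidden in the injected Brownian noise. Their trajectory bounds extend the Wasserstein CLT of Zhai (2018). They treat one step at a time, and are informative when the Brownian noise dominates the batch noise.

Behind that analysis lies a more basic question. How closely can a sum of independent vectors be coupled with a Gaussian when the dimension is large, the covariance is arbitrary, and the approximation must hold along a whole trajectory? A Wasserstein CLT bounds the Euclidean norm of the error. When the vector being approximated is a path or a function, that norm adds up the errors in all its coordinates, and the bound loses a power of their number.

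We prove a coupling theorem which controls every direction separately. If $X_1,\dots,X_n$ are independent and centered with $|X_i|\le\beta$, then $S=\sum_iX_i$ can be coupled with $G\sim\mathcal N(0,\operatorname{Cov}S)$ so that
$$
\sup_{|u|=1}\ \mathbb E\exp\Big(\frac{|\langle u,S-G\rangle|}{C\beta}\Big)\le2, \tag{1}
$$
where $C$ is universal. Thus, in each direction, the whole sum differs from a Gaussian by about the size of one summand.

### 1.1 Contributions

| Result | Quantity | Assumptions | Error |
|---|---|---|---|
| Zhai (2018) | $\mathcal W_2(S,G)$ | i.i.d. | $\beta\sqrt d\log n$ |
| Eldan et al. (2020) | $\mathcal W_2(S,G)$ | i.i.d. | $\beta\sqrt{d\log n}$ |
| Bonis (2020) | $\mathcal W_2(S,G)$ | i.i.d., isotropic | $\beta\sqrt d$ |
| **Theorem 1** | $\mathcal W_2(S,G)$ | independent | $\beta\sqrt d$ |
| **Theorem 1** | each projection of $S-G$ | independent | $\beta$ |
| Zaitsev (1998) | all partial sums | i.i.d., isotropic | $\beta d^{c}\log n$, $c>5$ |
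| **Theorem 3** | all partial sums | independent | $\beta\sqrt d\log^2n$ |
| Massart (1989), Rio (1994) | empirical process | uniform law | $n^{-1/(2d)}\operatorname{polylog}n$ |
| **Theorem 4** | empirical process | any law | $n^{-1/2}\log^{d+1}n$ |

*Table 1: Comparison with prior work. Here $d$ is the dimension, $n$ is the number of summands and $\beta$ bounds their norms. Constants in the last two rows depend on $d$.*

**Dimension-Free Coupling.** We prove (1) with no assumption on the covariance. Both the scale $\beta$ and the exponential tail are optimal.

**Coupling Error and Discrepancy.** For a given matrix, we show that the best uniform coupling error of its random signed column sums, maximized over sets of columns, equals its hereditary discrepancy up to logarithmic factors.

**Strong Approximation of Random Walks.** We couple all partial sums at once, with an error that is polylogarithmic in time and has the optimal dependence on dimension.

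**The Multivariate Empirical Process.** We obtain the optimal exponent $1/2$ in every dimension and for every distribution. To our knowledge, this exponent has been open for $d\ge3$ since the cases $d=1,2$ were settled in the 1970s.

**Pathwise Analysis of SGLD and RBM.** With step size $\eta$ and batch size $B$, replacing the batch noise by a Gaussian changes the trajectory by $\tilde O(\eta/B)$ over a fixed horizon. The fluctuations caused by the batch noise itself have order $\sqrt{\eta/B}$.

### 1.2 Related Work

**Wasserstein CLTs.** Sharp bounds in dimension one are known (Rio, 2011; Bobkov, 2018). Zhai (2018) proved the first bound in Table 1 and showed that $\beta\sqrt d$ is a lower bound. Eldan et al. (2020) reduced the logarithm using martingale embeddings. Bonis (2020) and Fang and Koike (2023) obtained optimal rates in $n$ for sums with identity covariance. Reducing a general sum to that case by whitening costs a condition number.

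**Strong Approximation.** Komlós, Major and Tusnády (1975) coupled one-dimensional walks and empirical processes with logarithmic error. Einmahl (1989) and Zaitsev (1998) treated walks in fixed dimension. High-dimensional versions such as Mies and Steland (2023) incur a power of $n$. Tusnády (1977) obtained $n^{-1/2}\log^2n$ for the bivariate uniform empirical process. For $d\ge3$, the bounds of Massart (1989) and Rio (1994, 1996) have exponents below $1/2$. See Beck (1985) for lower bounds and Cattaneo and Yu (2025) for recent developments.

**SGLD and RBM.** Diffusion approximations of stochastic gradient methods were studied by Li et al. (2017) and Cheng et al. (2020). Paulin and Whalley (2026) analyze stochastic gradient samplers through Gaussian convolution inequalities. Chen et al. (2026) obtain high-accuracy samplers by changing the algorithm. We leave the algorithm unchanged and allow the Brownian noise to vanish.

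**Techniques.** Building a Gaussian from the Brownian motion that drives a martingale embedding follows Eldan et al. (2020). Estimating scores along a heat flow follows Ledoux et al. (2015) and Bonis (2020). The latter also uses exchangeable pairs to cancel third-order terms. Chatterjee (2012) used Stein kernels for strong embeddings, and Lemma 3 is the forward–backward decomposition of Lyons and Zheng (1988). The form of (1) parallels the subgaussian form of Banaszczyk's vector balancing theorem (Banaszczyk, 1998; Bansal et al., 2018). Our main new ingredients are the anisotropic noise schedule (2) and the Stein kernel of Lemma 2.

### 1.3 Notation and Organization

We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, $\|\cdot\|_{\rm op}$ for the operator norm, and $\|V\|_p=(\mathbb E|V|^p)^{1/p}$. The letter $C$ denotes universal constants that may change between occurrences, and $C_d$ may depend on $d$. Functions of symmetric matrices are defined spectrally. A dot denotes a derivative in $t$.

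Sections 2 and 3 give the setup and assumptions. Section 4 states the technical results, and Section 5 states the main theorems. All proofs are in the appendices.

## 2 Preliminaries

**SGLD and RBM.** Both algorithms are recursions in $\mathbb R^D$ of the form
$$
\hat x_{k+1}=\hat x_k+\eta b(\hat x_k)+\eta\sum_{i=1}^m\mathbf N_i(\hat x_k,\xi_{k,i})+\sigma\sqrt\eta\,\epsilon_k. \tag{RB}
$$
Here the $\xi_{k,i}$ are i.i.d., $\mathbb E\mathbf N_i(x,\xi)=0$, and the $\epsilon_k\sim\mathcal N(0,I)$ are independent of each other and of the batches. For SGLD, $b=-\nabla F$ and $\mathbf N_i=(\nabla F-\nabla f(\cdot,\xi))/B$ for $i\le B$. For RBM with $n$ particles, $D=nd$ and there is one summand for each particle and batch position.

Let $\Sigma(x)=\sum_i\operatorname{Cov}\mathbf N_i(x,\xi)$. The CLT suggests comparing (RB) with
$$
y_{k+1}=y_k+\eta b(y_k)+\eta\Sigma(y_k)^{1/2}\tilde\epsilon_k+\sigma\sqrt\eta\,\epsilon_k, \tag{GB}
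$$
where the $\tilde\epsilon_k$ are further independent standard Gaussians. This replacement is the heuristic behind covariance correction in Das et al. (2023).

**The Interpolating Process.** Let $S=\sum_iX_i$ and $\Sigma=\operatorname{Cov}S$. Define
$$
Q_t=(1+t)I+t^{2/3}\Sigma^{1/3},\qquad t\ge0. \tag{2}
$$
Let $Z_t$ be a continuous centered Gaussian process with independent increments and covariance $Q_t$, independent of the $X_i$. Set $W_t=S+Z_t$. Let $\mu_t$ be its density and $s_t=\nabla\log\mu_t$ its score. Define
$$
\rho_t=\mathbb E[S\mid W_t]+\Sigma s_t(W_t),\qquad
\operatorname{div}_t\tau=\nabla\cdot\tau+\langle\tau,s_t\rangle .
$$
The vector $\rho_t$ would vanish if $S$ were Gaussian.

## 3 Assumptions

**Assumption 1 (Bounded Summands).** The vectors $X_i\in\mathbb R^d$ are independent and centered, and $|X_i|\le\beta$ almost surely.

The summands need not be identically distributed, and $\Sigma$ may be singular. The next assumption is used only in Theorem 5.

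**Assumption 2 (Regularity of the Recursion).** The drift $b$ is $L$-Lipschitz. For all $x,y$,
$$
|\mathbf N_i(x,\xi)|\le\beta,\qquad \operatorname{Tr}\Sigma(x)\le v^2,\qquad
\sum_i\mathbb E|\mathbf N_i(x,\xi)-\mathbf N_i(y,\xi)|^2\le\kappa^2|x-y|^2 .
$$

For $K$ steps, write $T=K\eta$ and $\Lambda=1+\eta L\sum_{k=0}^{K-1}\varrho^k$, where $\varrho$ is the Lipschitz constant of $x\mapsto x+\eta b(x)$. We always have $\Lambda\le e^{LT}$. If $\varrho\le1-\alpha\eta$, then $\Lambda\le1+L/\alpha$.

## 4 Technical Results

In this section Assumption 1 holds with $\beta=1$, and $p\ge2$. The lemmas are proved in Appendix A.

### 4.1 Construction of the Coupling

Running $W_t$ backwards produces a Gaussian process from which we build $G$. The error has an exact representation.

**Lemma 1.** *Let $\omega_t(\Sigma)=\dot Q_t\Sigma(\Sigma+Q_t)^{-2}$. There is a vector $G\sim\mathcal N(0,\Sigma)$ such that*
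$$
S-G=V+\int_0^\infty\omega_t(\Sigma)\rho_t\,dt,
$$
*where $\|\langle u,V\rangle\|_p\le Cp|u|$ for all $u$ and $p$. The integral converges absolutely in every $L^p$.*

### 4.2 Stein Kernel and Forward–Backward Analysis

We next write each projection of $\rho_t$ as the divergence of a small vector field.

**Lemma 2.** *There is a matrix field $\mathcal T_t(y)$, smooth on $(0,\infty)\times\mathbb R^d$, with the following property. For every $w\in\mathbb R^d$, the field $\tau=\mathcal T_tw$ satisfies $\langle w,\rho_t\rangle=-\operatorname{div}_t\tau(W_t)$ and*
$$
\big\|\dot Q_t^{-1/2}\tau(W_t)\big\|_p\le C\Big[\Big(\sqrt p+\frac p{\sqrt t}\Big)|\Sigma^{1/2}w|+p|w|\Big].
$$

The largest eigenvalue of $\Sigma$ does not appear in this bound. The term $t^{2/3}\Sigma^{1/3}$ in (2) supplies enough smoothing in directions of large variance to control their nonlinear effect on the other directions.

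Integrating Lemma 2 by the triangle inequality would lose a logarithm. The next lemma lets different times add in squares.

**Lemma 3.** *Let $\tau_t(y)$ be smooth apart from finitely many jumps in $t$. For $0<t_0<t_1<\infty$,*
$$
\Big\|\int_{t_0}^{t_1}\operatorname{div}_t\tau_t(W_t)\,dt\Big\|_p^2\le Cp\int_{t_0}^{t_1}\big\|\dot Q_t^{-1/2}\tau_t(W_t)\big\|_p^2\,dt .
$$

## 5 Results for Random Sums, SGLD and RBM

### 5.1 The Dimension-Free Coupling

**Theorem 1.** *Under Assumption 1, there is a coupling of $S$ and $G\sim\mathcal N(0,\Sigma)$ such that*
$$
\|\langle u,S-G\rangle\|_p\le Cp\beta|u|\qquad\text{for all }u\in\mathbb R^d\text{ and }p\ge2 .
$$
*In particular, (1) holds, $\mathbb E(S-G)(S-G)^\top\preceq C\beta^2I$, and $\mathcal W_p(S,G)\le Cp\beta\sqrt d$.*

The proof is in Appendix B.

**Tightness.** If $S$ has $d$ independent coordinates equal to $\pm\beta$, every coupling has $\|S-G\|_2\ge c\beta\sqrt d$ for a universal $c>0$. If $S$ is a sum of $n$ random signs, every coupling has
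$$
\mathbb P(|S-G|>n)\ge\mathbb P(G>2n)\ge e^{-Cn}.
$$
Hence neither the scale nor the tail can be improved uniformly.

**Connection to Discrepancy.** Let $A$ be a matrix with $m$ rows. For a set $J$ of columns, let $\varepsilon$ be a vector of independent random signs and $g$ a standard Gaussian vector, both indexed by $J$. Define
$$
\operatorname{cpl}(A)=\max_J\ \inf_{\text{couplings}}\mathbb E\|A_J(\varepsilon-g)\|_\infty .
$$
Let $\gamma_2(A)$ be the infimum, over factorizations $A=UV$, of the largest row norm of $U$ times the largest column norm of $V$.

**Theorem 2.** $\ \dfrac{\gamma_2(A)}{C\log(2m)}\le\operatorname{cpl}(A)\le C\log(2m)\,\gamma_2(A)$.

The quantity $\gamma_2(A)$ equals the hereditary discrepancy of $A$ up to logarithmic factors (Matoušek et al., 2020). Thus discrepancy determines the achievable coupling error.

### 5.2 Strong Approximation

**Theorem 3 (Random Walks).** *Let $(X_{k,i})_{k\le K,\,i\le m}$ satisfy Assumption 1. This array can be coupled with independent vectors $Y_k\sim\mathcal N(0,\sum_i\operatorname{Cov}X_{k,i})$ so that the errors $\Delta_k=\sum_{j\le k}(\sum_iX_{j,i}-Y_j)$ satisfy*
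$$
\Big\|\max_{k\le K}|\langle u,\Delta_k\rangle|\Big\|_p\le C\beta\log(2K)(p+\log K)
$$
*for every unit vector $u$ and $p\ge2$. The same bound multiplied by $\sqrt d$ holds for $\|\max_k|\Delta_k|\|_p$.*

**Theorem 4 (Empirical Processes).** *Let $F_n$ be the empirical distribution function of $n\ge2$ independent samples from any distribution function $F$ on $\mathbb R^d$. The sample can be coupled with a centered Gaussian process $\mathbb B$ of covariance $F(x\wedge y)-F(x)F(y)$ so that, for all $r\ge0$,*
$$
\mathbb P\Big(\sup_x\big|\sqrt n(F_n(x)-F(x))-\mathbb B(x)\big|>\frac{C_d(\log n)^d(\log n+r)}{\sqrt n}\Big)\le e^{-r}.
$$

Theorems 2–4 are proved in Appendix C.

**Optimality.** The factor $\sqrt d$ in Theorem 3 is necessary by the first example above. The exponent $1/2$ in Theorem 4 is optimal because, for the uniform law, $\sqrt nF_n$ has jumps of size $n^{-1/2}$ while $\mathbb B$ is continuous. The logarithmic powers are not sharp. For $d=1,2$, Theorem 4 has one more logarithm than the classical results, as does Theorem 3 in fixed dimension.

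### 5.3 Pathwise Analysis of SGLD and RBM

**Theorem 5.** *Let Assumption 2 hold and let $\hat x_0=y_0$. For every $\sigma\ge0$, the recursions (RB) and (GB) can be coupled, with the same $\epsilon_k$, so that*
$$
\Big\|\max_{k\le K}|\hat x_k-y_k|\Big\|_2\le C\eta\Big(\Lambda\beta\sqrt D\log^2(2K)+\Lambda^2\kappa vT\Big).
$$

The proof is in Appendix D.

**SGLD.** Suppose the error of one stochastic gradient is bounded by $R$ and is $M$-Lipschitz in mean square. Then $\beta=R/B$, $v=R/\sqrt B$ and $\kappa=M/\sqrt B$. The bound becomes
$$
\frac{C\eta R}{B}\Big(\Lambda\sqrt d\log^2(2K)+\Lambda^2MT\Big). \tag{3}
$$
This includes batch size one, and also stochastic gradient descent, where $\sigma=0$.

**RBM.** Suppose the interaction kernel is bounded by $R$ and is $M$-Lipschitz in each argument. Then we may take $\beta=2R/B$, $v=R\sqrt{n/B}$ and $\kappa=2M/\sqrt B$. After division by $\sqrt n$, the root-mean-square error per particle is again bounded by (3).

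**Tightness.** Take $b=0$, $\sigma=0$, $B=1$ and $\hat x_0=0$, with noise uniform on $\{\pm Re_j\}$. Then $\hat x_K\in\eta R\,\mathbb Z^d$. For $K\ge d$, the Gaussian $y_K$ has root-mean-square distance at least $c\eta R\sqrt d$ from this lattice. Thus the first term of (3) is sharp up to logarithms when $B=1$.

## 6 Conclusion and Future Work

A sum of independent bounded vectors can be replaced by a Gaussian at a constant cost in each direction. This gives strong approximations of walks, empirical processes and random batch algorithms that are optimal up to logarithms. It remains to find the sharp logarithmic powers and to replace boundedness by moment conditions. Our coupling also depends on the entire sum at once, so using it to design an online sampler would require further ideas.

## References

- W. Banaszczyk. Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. *Random Struct. Algorithms*, 1998.
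- N. Bansal, D. Dadush, S. Garg, S. Lovett. The Gram–Schmidt walk: a cure for the Banaszczyk blues. *STOC*, 2018.
- M. Barlow, M. Yor. Semi-martingale inequalities via the Garsia–Rodemich–Rumsey lemma, and applications to local times. *J. Funct. Anal.*, 1982.
- J. Beck. Lower bounds on the approximation of the multivariate empirical process. *Z. Wahrsch.*, 1985.
- S. Bobkov. Berry–Esseen bounds and Edgeworth expansions in the central limit theorem for transport distances. *PTRF*, 2018.
- T. Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *PTRF*, 2020.
- M. Cattaneo, R. Yu. Strong approximations for empirical processes indexed by Lipschitz functions. *Ann. Statist.*, 2025.
- S. Chatterjee. A new approach to strong embeddings. *PTRF*, 2012.
- F. Chen, S. Chewi, C. Daskalakis, A. Rakhlin. High-accuracy log-concave sampling with stochastic queries. arXiv:2602.14342, 2026.
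- X. Cheng, D. Yin, P. Bartlett, M. Jordan. Stochastic gradient and Langevin processes. *ICML*, 2020.
- A. Das, D. Nagaraj, A. Raj. Utilising the CLT structure in stochastic gradient based sampling: improved analysis and faster algorithms. *COLT*, 2023.
- U. Einmahl. Extensions of results of Komlós, Major, and Tusnády to the multivariate case. *J. Multivariate Anal.*, 1989.
- R. Eldan, D. Mikulincer, A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.*, 2020.
- X. Fang, Y. Koike. From $p$-Wasserstein bounds to moderate deviations. *Electron. J. Probab.*, 2023.
- S. Jin, L. Li, J.-G. Liu. Random batch methods (RBM) for interacting particle systems. *J. Comput. Phys.*, 2020.
- J. Komlós, P. Major, G. Tusnády. An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch.*, 1975.
- M. Ledoux, I. Nourdin, G. Peccati. Stein's method, logarithmic Sobolev and transport inequalities. *GAFA*, 2015.
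- Q. Li, C. Tai, W. E. Stochastic modified equations and adaptive stochastic gradient algorithms. *ICML*, 2017.
- T. Lyons, W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque*, 1988.
- P. Massart. Strong approximation for multivariate empirical and related processes, via KMT constructions. *Ann. Probab.*, 1989.
- J. Matoušek, A. Nikolov, K. Talwar. Factorization norms and hereditary discrepancy. *IMRN*, 2020.
- F. Mies, A. Steland. Sequential Gaussian approximation for nonstationary time series in high dimensions. *Bernoulli*, 2023.
- D. Paulin, P. Whalley. Theoretical guarantees for stochastic gradient sampling methods via Gaussian convolution inequalities. arXiv:2604.24632, 2026.
- I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.*, 1994.
- G. Pisier. Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Math.* 1206, 1986.
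- E. Rio. Local invariance principles and their application to density estimation. *PTRF*, 1994.
- E. Rio. Vitesses de convergence dans le principe d'invariance faible pour la fonction de répartition empirique multivariée. *C. R. Acad. Sci. Paris*, 1996.
- E. Rio. Asymptotic constants for minimal distance in the central limit theorem. *Electron. Commun. Probab.*, 2011.
- G. Tusnády. A remark on the approximation of the sample DF in the multidimensional case. *Period. Math. Hungar.*, 1977.
- C. Villani. *Optimal Transport: Old and New*. Springer, 2009.
- M. Welling, Y. W. Teh. Bayesian learning via stochastic gradient Langevin dynamics. *ICML*, 2011.
- A. Zaitsev. Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments. *ESAIM Probab. Stat.*, 1998.
- A. Zhai. A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. *PTRF*, 2018.

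## Appendix A Proofs of the Technical Results

### A.1 Standard Inequalities

We use the following facts for $p\ge2$. Their constants do not depend on dimension.

**(F1)** (Pinelis, 1994.) If the $V_i$ are independent centered Euclidean vectors with $|V_i|\le a$, then
$$
\Big\|\sum_iV_i\Big\|_p\le C\Big(\sqrt p\,\Big(\sum_i\mathbb E|V_i|^2\Big)^{1/2}+pa\Big).
$$

**(F2)** (Barlow and Yor, 1982.) A continuous local martingale started at zero satisfies $\|M_t\|_p\le C\sqrt p\,\|\langle M\rangle_t^{1/2}\|_p$.

**(F3)** (Pisier, 1986.) If $\epsilon$ is standard Gaussian and $\Psi$ is a smooth Lipschitz map between Euclidean spaces, then $\|\Psi(\epsilon)-\mathbb E\Psi(\epsilon)\|_p\le C\sqrt p\,\|\nabla\Psi(\epsilon)\|_p$.

### A.2 Proof of Lemma 1

For $0\le r<t$, Gaussian integration by parts gives
$$
\begin{aligned}
\mathbb E[Z_t\mid W_t]&=-Q_ts_t(W_t),\\
\mathbb E[W_t-W_r\mid W_t]&=-(Q_t-Q_r)s_t(W_t),\\
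\mathbb E[s_r(W_r)\mid W_t]&=s_t(W_t).
\end{aligned} \tag{4}
$$
The first identity shows that $\|\rho_t\|_p$ is bounded in $t$. Moreover, $\omega_t(\Sigma)$ is $O(t^{-1/3})$ near zero and $O(t^{-2})$ at infinity. This proves absolute convergence.

Define
$$
\hat Z_t=W_t-W_0+\int_0^t\dot Q_rs_r(W_r)\,dr. \tag{5}
$$
By (4) and the Markov property, $\mathbb E[\hat Z_t-\hat Z_r\mid W_{t'},\,t'\ge t]=0$. Hence $\hat Z$, read backwards from any finite time, is a continuous martingale with deterministic quadratic variation. By Lévy's characterization, it has independent Gaussian increments with covariances $Q_t-Q_r$.

Put $A_t=\Sigma(\Sigma+Q_t)^{-1}$. All the matrices here commute, so
$$
d(A_tW_t)=A_t\,d\hat Z_t-A_t\dot Q_t\big[(\Sigma+Q_t)^{-1}W_t+s_t(W_t)\big]dt .
$$
Since $W_t=\mathbb E[S\mid W_t]-Q_ts_t(W_t)$, the bracket equals $(\Sigma+Q_t)^{-1}\rho_t$. Also $A_tW_t\to0$ in $L^2$ as $t\to\infty$, because its covariance is $\Sigma^2(\Sigma+Q_t)^{-1}$. Therefore
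$$
A_0W_0=G_0+\int_0^\infty\omega_t(\Sigma)\rho_t\,dt,\qquad G_0=-\int_0^\infty A_t\,d\hat Z_t .
$$
The vector $G_0$ is centered Gaussian with covariance
$$
\int_0^\infty A_t^2\dot Q_t\,dt=\Sigma^2(\Sigma+I)^{-1}=\Sigma-A_0 .
$$
Set $G=G_0+A_0^{1/2}\epsilon'$, with $\epsilon'$ an independent standard Gaussian. Then $G\sim\mathcal N(0,\Sigma)$, and the representation holds with
$$
V=(\Sigma+I)^{-1}S-A_0Z_0-A_0^{1/2}\epsilon' .
$$
The last two terms are Gaussian with covariance at most $I$. The first is a sum of independent centered vectors of norm at most one, with total covariance at most $I$. Applying (F1) to its projections completes the proof. ∎

### A.3 Proof of Lemma 2

Fix $t>0$ and omit it from the notation. Write $W=S+Q^{1/2}\epsilon$ with $\epsilon$ standard Gaussian. Let the $X_i'$ be independent copies of the $X_i$, and put
$$
D_i=X_i'-X_i,\qquad g_i=\langle w,D_i\rangle,\qquad a_i=Q^{-1/2}D_i,\qquad c_i=|a_i|^2/2 .
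$$
Then $|D_i|\le2$, $c_i\le2$ and $\sum_i\mathbb ED_iD_i^\top=2\Sigma$.

**Step 1: A bounded weight.** For $\ell\in\mathbb R$ and $0\le c\le2$, define
$$
\chi(\ell,c)=\frac1{1+e^\ell}\int_0^1e^{r\ell+r(1-r)c}\,dr .
$$
The substitution $r\mapsto1-r$ shows that $\chi$ is even in $\ell$. With $\theta=e^\ell/(1+e^\ell)$, we have $e^{r\ell}/(1+e^\ell)=\theta^r(1-\theta)^{1-r}$. The logarithmic derivative of this function in $\ell$ is $r-\theta$. Consequently $\chi$, $\partial_\ell\chi$ and $\partial_\ell^2\chi$ are bounded by a universal constant.

Fix a vector $a$ with $|a|\le2$, and let $c=|a|^2/2$ and $\ell=\langle a,\epsilon\rangle-c$. The density of $\epsilon+ra$ relative to that of $\epsilon$ is $e^{r\ell+r(1-r)c}$. Thus, for bounded $h$,
$$
\begin{aligned}
\int_0^1\mathbb Eh(\epsilon+ra)\,dr
&=\mathbb E\big[h(\epsilon)\chi(\ell,c)(1+e^\ell)\big]\\
&=\mathbb E\big[h(\epsilon)\chi(\langle a,\epsilon\rangle-c,c)\big]
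+\mathbb E\big[h(\epsilon+a)\chi(\langle-a,\epsilon\rangle-c,c)\big].
\end{aligned}\tag{6}
$$
The last equality uses the Gaussian shift by $a$ and the evenness of $\chi$. Taking $h=1$ and using the symmetry of $\epsilon$ gives
$$
\mathbb E\chi(\langle a,\epsilon\rangle-c,c)=\tfrac12. \tag{7}
$$

**Step 2: The Stein identity.** Write $\chi_i=\chi(\langle a_i,\epsilon\rangle-c_i,c_i)$, and let $f\in C_c^\infty(\mathbb R^d)$. Swapping $X_i$ and $X_i'$ preserves the joint law, exchanges $W$ with $W+D_i$, and negates $D_i$, $g_i$ and $a_i$. Hence
$$
\begin{aligned}
2\mathbb E[\langle w,X_i\rangle f(W)]
&=\mathbb E\big[g_i\big(f(W+D_i)-f(W)\big)\big]\\
&=\int_0^1\mathbb E\big[g_i\langle D_i,\nabla f(W+rD_i)\rangle\big]dr\\
&=2\mathbb E\big[g_i\chi_i\langle D_i,\nabla f(W)\rangle\big].
\end{aligned}
$$
For the last line, apply (6) conditionally on all the $X_j$ and $X_j'$. The two resulting terms agree after the swap.

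Now sum over $i$ and use $\mathbb E[s(W)f(W)]=-\mathbb E\nabla f(W)$. This gives
$$
\mathbb E[\langle w,\rho\rangle f(W)]=\mathbb E\langle H,\nabla f(W)\rangle,
\qquad H=\sum_ig_i\chi_iD_i-\Sigma w .
$$
Define $\tau(y)=\mathbb E[H\mid W=y]$, which is linear in $w$. By Bayes' formula, it is a quotient of Gaussian-weighted expectations over the bounded variables $X_j,X_j'$. It is therefore smooth in $(t,y)$. Integration by parts yields $\langle w,\rho\rangle=-\operatorname{div}_t\tau(W)$. By Jensen's inequality, it remains to bound $\|\dot Q^{-1/2}H\|_p$.

**Step 3: The fluctuation term.** Conditionally on $\epsilon$, the vectors $g_i\chi_iD_i$ are independent. Their norms are at most $C|w|$, and their second moments sum to at most $C|\Sigma^{1/2}w|^2$. Since $\dot Q\succeq I$, (F1) gives
$$
\big\|\dot Q^{-1/2}(H-\mathbb E[H\mid\epsilon])\big\|_p\le C\big(\sqrt p\,|\Sigma^{1/2}w|+p|w|\big). \tag{8}
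$$

**Step 4: The conditional mean.** Let $\Psi(z)=\dot Q^{-1/2}\mathbb E[H\mid\epsilon=z]$. By (7), $\mathbb E\Psi(\epsilon)=0$. Each $D_i$ is symmetric, so $\Psi$ is even and $\mathbb E\nabla\Psi(\epsilon)=0$. Two applications of (F3) give
$$
\|\Psi(\epsilon)\|_p\le Cp\sup_z|\nabla^2\Psi(z)|. \tag{9}
$$
Fix $z$ and set $h_i=g_i\,\partial_\ell^2\chi(\langle a_i,z\rangle-c_i,c_i)$, so that $|h_i|\le C|g_i|$. Then
$$
\nabla^2\Psi(z)=\sum_i\mathbb E\big[h_i(\dot Q^{-1/2}D_i)\otimes(Q^{-1/2}D_i)\otimes(Q^{-1/2}D_i)\big].
$$
Put $P=tI+t^{2/3}\Sigma^{1/3}$. The schedule (2) satisfies
$$
Q\succeq P,\qquad \dot Q\succeq\frac{2}{3t}P,\qquad \|\Sigma P^{-3}\|_{\rm op}\le t^{-2}. \tag{10}
$$
Work in an eigenbasis of $\Sigma$, and let $P_j$ be the eigenvalues of $P$. The tensor $m_{jkl}=\sum_i\mathbb E[h_iD_{ij}D_{ik}D_{il}]$ is symmetric. By (10) and the arithmetic–geometric mean inequality,
$$
|\nabla^2\Psi(z)|^2\le\frac{3t}2\sum_{j,k,l}\frac{m_{jkl}^2}{P_jP_kP_l}
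\le\frac{3t}2\sum_{j,k,l}\frac{m_{jkl}^2}{P_j^3}.
$$
For fixed $k,l$, test against a unit vector and apply Cauchy–Schwarz to obtain
$$
\sum_j\frac{m_{jkl}^2}{P_j^3}
=\Big|\sum_i\mathbb E\big[h_iD_{ik}D_{il}\,P^{-3/2}D_i\big]\Big|^2
\le2\|\Sigma P^{-3}\|_{\rm op}\sum_i\mathbb E\big[h_i^2D_{ik}^2D_{il}^2\big].
$$
Summing over $k,l$ and using $|D_i|\le2$ gives $|\nabla^2\Psi(z)|^2\le Ct^{-1}|\Sigma^{1/2}w|^2$. Together with (8) and (9), this proves the lemma. ∎

### A.4 Proof of Lemma 3

Put $\phi_t=\dot Q_t^{-1}\tau_t$. On an interval without jumps, the backward and forward Itô integrals of $\phi_t(W_t)$ against $W$ differ by their quadratic covariation. This covariation is
$$
\int\operatorname{Tr}(\dot Q_t\nabla\phi_t)(W_t)\,dt=\int\nabla\cdot\tau_t(W_t)\,dt .
$$
Substituting (5) and summing over such intervals gives
$$
\int_{t_0}^{t_1}\operatorname{div}_t\tau_t(W_t)\,dt
=\int_{t_0}^{t_1}\langle\phi_t(W_t),\overleftarrow{d\hat Z_t}\rangle
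-\int_{t_0}^{t_1}\langle\phi_t(W_t),dZ_t\rangle .
$$
The first integral is a continuous local martingale in the backward filtration of $W$. The second is one in the forward filtration of $(S,Z)$. Each has quadratic variation $\int_{t_0}^{t_1}|\dot Q_t^{-1/2}\tau_t(W_t)|^2dt$. Apply (F2) to each, followed by Minkowski's inequality in $L^{p/2}$. ∎

## Appendix B Proof of Theorem 1

Rescale so that $\beta=1$, and use the coupling of Lemma 1. This coupling does not depend on $p$ or $u$. Fix $p\ge2$ and $|u|\le1$. By splitting $u$ into two parts, we may assume that it is supported either on eigenvalues of $\Sigma$ below $p$, or on eigenvalues at least $p$.

In the first case, $\langle u,S\rangle$ and $\langle u,G\rangle$ have variance at most $p$. Both have $L^p$ norm at most $Cp$, by (F1) and the Gaussian moment bound.

In the second case, it suffices by Lemma 1 to bound $\int_0^\infty\langle\omega_t(\Sigma)u,\rho_t\rangle\,dt$. For an eigenvalue $\lambda$, write $Q_t(\lambda)$ and $\omega_t(\lambda)$ for the corresponding scalars. Since $\dot Q_t(\lambda)=1+\frac23(\lambda/t)^{1/3}$, we have
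$$
\lambda\omega_t(\lambda)\le\dot Q_t(\lambda),\qquad
\omega_t(\lambda)\le
\begin{cases}2\lambda^{-2/3}t^{-1/3},&t\le\lambda,\\ 2\lambda t^{-2},&t\ge\lambda.\end{cases} \tag{11}
$$
For $\lambda\ge p$, let $t_\lambda=p^{3/2}\lambda^{-1/2}$. Then $t_\lambda\le p\le\lambda$.

Split $\omega_t(\Sigma)u=w_t^++w_t^-$. The component at eigenvalue $\lambda$ is placed in $w_t^+$ when $t\ge t_\lambda$, and in $w_t^-$ otherwise. Both functions have finitely many jumps. By absolute convergence, we may apply Lemma 3 on $[\delta,1/\delta]$ and let $\delta\to0$.

**Late times.** On the relevant eigenspaces, $p^2|w|^2\le p|\Sigma^{1/2}w|^2$. Lemmas 2 and 3 therefore give
$$
\Big\|\int_0^\infty\langle w_t^+,\rho_t\rangle dt\Big\|_p^2
\le Cp\,\sup_{\lambda\ge p}\int_{t_\lambda}^\infty\Big(p+\frac{p^2}t\Big)\lambda\omega_t(\lambda)^2\,dt .
$$
By (11),
$$
\int_0^\infty\lambda\omega_t(\lambda)^2dt\le12+\frac43,\qquad
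\int_{t_\lambda}^\infty\frac{\lambda\omega_t(\lambda)^2}{t}\,dt
\le6\lambda^{-1/3}t_\lambda^{-2/3}+\frac1\lambda\le\frac7p .
$$
The late contribution thus has $L^p$ norm at most $Cp$.

**Early times.** We use the definition of $\rho_t$ directly:
$$
\langle w_t^-,\rho_t\rangle=\mathbb E[\langle w_t^-,S\rangle\mid W_t]+\operatorname{div}_t(\Sigma w_t^-)(W_t).
$$
The field $\Sigma w_t^-$ is constant in space. By Lemma 3 and (11), the integral of the second term has squared $L^p$ norm at most
$$
Cp\sup_{\lambda\ge p}\int_0^{t_\lambda}\dot Q_t(\lambda)\,dt
=Cp\sup_{\lambda\ge p}(t_\lambda+p)\le Cp^2 .
$$
For the first term, $w_t^-=0$ when $t>p$, and (11) gives $|\Sigma^{1/2}w_t^-|\le2p^{-1/6}t^{-1/3}$. By Jensen's inequality and (F1), its integral has $L^p$ norm at most
$$
C\int_0^p\big(\sqrt p\,|\Sigma^{1/2}w_t^-|+p|w_t^-|\big)dt
\le Cp^{1/3}\int_0^pt^{-1/3}dt\le Cp .
$$

This proves the moment bound. Expanding the exponential gives (1), and taking $p=2$ gives the matrix inequality. Finally,
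$$
\|S-G\|_p^2\le\sum_{j=1}^d\|\langle e_j,S-G\rangle\|_p^2\le Cp^2d,
$$
which gives the Wasserstein bound. ∎

## Appendix C Analysis of Discrepancy, Walks and Empirical Processes

A coupling of functions of two random objects extends to a coupling of the objects themselves, by sampling each from its conditional law. We call this gluing.

### C.1 Proof of Theorem 2

Given $A=UV$, apply Theorem 1 to the vectors $\varepsilon_iV_i$ for $i\in J$, where $V_i$ is the $i$-th column of $V$. By gluing, the Gaussian can be written as $V_Jg$. Test against the $m$ rows of $U$, and take $p=2+\log m$. This gives the upper bound.

For the lower bound, let $A'$ be a nonsingular $k\times k$ submatrix with column set $J$. Put $r=|\det A'|^{1/k}/4$. Under any coupling, a union bound over sign vectors and the bound on the Gaussian density give
$$
\mathbb P\big(\|A_J(\varepsilon-g)\|_\infty\le r\big)
\le\frac{2^k(2r)^k}{(2\pi)^{k/2}|\det A'|}=(2\pi)^{-k/2}<\frac12 .
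$$
Hence $\operatorname{cpl}(A)\ge\operatorname{detlb}(A)/8$, where $\operatorname{detlb}(A)$ is the maximum of $|\det A'|^{1/k}$ over square submatrices. Matoušek et al. (2020) prove that $\gamma_2(A)\le C\log(2m)\operatorname{detlb}(A)$, which completes the proof. ∎

### C.2 Proof of Theorem 3

Index the times by the leaves of a binary tree with $h=\lceil\log_2K\rceil+1$ levels. Let $v_j$ be the indicator vector of the dyadic intervals containing $j$, so that $|v_j|^2=h$.

Each prefix $\{1,\dots,k\}$ is a disjoint union of at most $h$ dyadic intervals. Let $z_k$ be the indicator vector of those intervals. Then $|z_k|^2\le h$ and $\langle z_k,v_j\rangle=\mathbf 1_{j\le k}$.

Apply Theorem 1 to the vectors $v_j\otimes X_{j,i}$, whose norms are at most $\beta\sqrt h$. The resulting Gaussian has the law of $\sum_jv_j\otimes Y_j$, so we may write it in that form by gluing. Testing against $z_k\otimes u$ gives
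$$
\|\langle u,\Delta_k\rangle\|_q\le Cq\beta h\qquad\text{for all }q\ge2 .
$$
With $q=p+\log K$, taking the maximum over $k$ costs at most $K^{1/q}\le e$. The Euclidean bound follows from $\max_k|\Delta_k|^2\le\sum_j\max_k\langle e_j,\Delta_k\rangle^2$ and Minkowski's inequality. ∎

### C.3 Proof of Theorem 4

By Sklar's theorem, the samples are coordinatewise quantile transforms of vectors with uniform marginals. Their empirical distribution function is that of those vectors, evaluated at the values of the marginal distribution functions. We may therefore assume that $F$ is supported on $[0,1]^d$ and has uniform marginals. Then
$$
\mathbb E(\mathbb B(x)-\mathbb B(y))^2\le\|x-y\|_1,
$$
and we take a continuous version of $\mathbb B$.

**On the grid.** Choose $m=2^J\in[n,2n)$, and put $h=J+1$. Consider all boxes that are products of half-open dyadic intervals of lengths $1,\frac12,\dots,\frac1m$. Each sample belongs to $h^d$ such boxes. Its centered vector of box indicators therefore has norm at most $2h^{d/2}$.

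Apply Theorem 1 to these $n$ vectors. The Gaussian has the law of the increments of $\sqrt n\,\mathbb B$ over the boxes, so we can realize it in this way by gluing.

For each point $x$ of the grid with spacing $1/m$, the box $(0,x]$ is a disjoint union of at most $h^d$ dyadic boxes. The corresponding test vector has norm at most $h^{d/2}$. By (1) and a union bound over the $(m+1)^d$ grid points, with probability at least $1-e^{-r}/3$,
$$
\max_{x\text{ in the grid}}\big|n(F_n-F)(x)-\sqrt n\,\mathbb B(x)\big|\le C_dh^d(\log n+r).
$$

**Off the grid.** Let $x^-$ be obtained by rounding each coordinate of $x$ down to the grid. The set $(0,x]\setminus(0,x^-]$ lies in a union of $d$ coordinate slabs of width $1/m$. Each of the $dm$ slabs contains a binomial number of samples with mean at most one. Thus, with probability at least $1-e^{-r}/3$,
$$
\sup_xn\big|(F_n-F)(x)-(F_n-F)(x^-)\big|\le C_d(\log n+r).
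$$
On each grid cell, the process $\sqrt n(\mathbb B(x)-\mathbb B(x^-))$ has variance at most $d$. Its canonical distance is at most $\sqrt{n\|x-y\|_1}$. Dudley's entropy bound shows that its expected absolute supremum on the cell is at most $C_d$.

Gaussian concentration and a union bound over cells now bound this oscillation by $C_d\sqrt{\log n+r}$, with probability at least $1-e^{-r}/3$. Adding the three estimates and dividing by $\sqrt n$ proves the theorem. ∎

## Appendix D Proof of Theorem 5

**A stability estimate.** Write $\Phi(x)=x+\eta b(x)$. Suppose two sequences satisfy $x_0=x_0'$ and
$$
x_{k+1}-x_{k+1}'=\Phi(x_k)-\Phi(x_k')+E_{k+1}-E_k,\qquad E_0=0 .
$$
Set $z_k=x_k-x_k'-E_k$. Then
$$
z_{k+1}=\Phi(x_k)-\Phi(x_k'+E_k)+\eta\big(b(x_k'+E_k)-b(x_k')\big),
$$
so $|z_{k+1}|\le\varrho|z_k|+\eta L|E_k|$. It follows that
$$
\max_{k\le K}|x_k-x_k'|\le\Lambda\max_{k\le K}|E_k|. \tag{12}
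$$

**Freezing the noise.** Condition on the initial point and on all the $\epsilon_k$. The recursion without batch noise,
$$
\bar x_{k+1}=\Phi(\bar x_k)+\sigma\sqrt\eta\,\epsilon_k,\qquad\bar x_0=\hat x_0,
$$
is then deterministic. Write $U_k(x)=\sum_i\mathbf N_i(x,\xi_{k,i})$. By (12) and Doob's inequality,
$$
\|\max_k|\hat x_k-\bar x_k|\|_2\le2\Lambda\eta v\sqrt K .
$$
The differences $U_k(\hat x_k)-U_k(\bar x_k)$ are martingale increments. A second application of Doob's inequality gives
$$
\Big\|\max_{k\le K}\Big|\eta\sum_{j<k}\big(U_j(\hat x_j)-U_j(\bar x_j)\big)\Big|\Big\|_2\le4\Lambda\kappa v\eta T. \tag{13}
$$

Construct (GB) as follows. Given the past, draw a centered Gaussian pair $(\zeta_k,\bar\zeta_k)$ with the covariance of
$$
\Big(\sum_i\mathbf N_i(y_k,\xi_i),\ \sum_i\mathbf N_i(\bar x_k,\xi_i)\Big),
$$
where the $\xi_i$ are fresh samples. Use $\eta\zeta_k$ as the batch term in the update. This gives $y$ the required law.

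The $\bar\zeta_k$ are independent with laws $\mathcal N(0,\Sigma(\bar x_k))$, since these conditional laws do not depend on the past. The preceding argument also proves (13) with the increments $\zeta_j-\bar\zeta_j$.

**Coupling.** The vectors $\mathbf N_i(\bar x_k,\xi_{k,i})$ satisfy Assumption 1. Theorem 3 therefore provides a coupling with
$$
\Big\|\max_{k\le K}\Big|\eta\sum_{j<k}\big(U_j(\bar x_j)-\bar\zeta_j\big)\Big|\Big\|_2\le C\eta\beta\sqrt D\log^2(2K). \tag{14}
$$
An optimal coupling for this continuous cost can be chosen measurably in the conditioning variables (Villani, 2009, Corollary 5.22). Extend it to both recursions by gluing.

Estimate (13) and its Gaussian counterpart each concern the law of only one recursion, so they remain valid under this coupling. Apply (12) with $E_k=\eta\sum_{j<k}(U_j(\hat x_j)-\zeta_j)$, and bound $E_k$ by these two estimates and (14). The resulting bound is uniform in the conditioning variables, which proves the theorem. ∎
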